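# Bass–Serre rigidity beyond normalizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chifan and Houdayer located the relative commutants of nonamenable subalgebras in an amalgamated free product, and Ioana and Vaes extended this to normalizers. We extend it to quasi-normalizers and to arbitrarily long chains of commuting or quasi-normalizing subalgebras, in every tracial amalgamated free product. For free products of Connes embeddable algebras we also locate all subalgebras of zero 1-bounded entropy. This gives a Peterson–Thom theorem for such free products and new Kurosh-type theorems.

## 1. Introduction

All tracial von Neumann algebras in the statements have separable predual. Let $M=M_1*_BM_2$ be a tracial amalgamated free product, $q\in M$ a nonzero projection, and $A\subset qMq$ a von Neumann subalgebra with unit $q$. We use three standard notions.

* *Intertwining.* By Popa's criterion [Po], $A\not\prec_M P$ if and only if there are $u_n\in\mathcal U(A)$ with $\|E_P(xu_ny)\|_2\to0$ for all $x,y\in M$.
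* $A$ is *amenable relative to* $P$ if $\langle M,e_P\rangle$ has an $A$-central positive functional restricting to $\tau(q\,\cdot)$ on $M$ [OP].
* The *quasi-normalizer* $\mathrm{QN}(A)$ is the $*$-algebra of all $x\in qMq$ for which there are finitely many $x_k\in qMq$ with $Ax\subset\sum x_kA$ and $xA\subset\sum Ax_k$.

### Previous results

The main theorem of Chifan and Houdayer [CH, Theorem 1.1] says that if $B$ is amenable and $P\subset M$ has no amenable direct summand, then $P'\cap M\prec_M M_i$ for some $i$. The strongest general form that I know is due to Vaes [Va, Theorem A], improving on Ioana [Io]:

> If $A$ is amenable relative to $M_1$ or $M_2$, then $A\prec_MB$, or $\mathcal N_{qMq}(A)''\prec_M M_i$ for some $i$, or $\mathcal N_{qMq}(A)''$ is amenable relative to $B$.

Its proof rests on the theorem of Popa and Vaes [PV], and hence on weak amenability of free groups. Semifinite and type III versions are in [HU].

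More is known in two special situations.

* **Free group factors.** Every subalgebra $Q$ with zero 1-bounded entropy $h(Q:M)$ is amenable. This is Hayes' solution of the Peterson–Thom conjecture [Ha2], completed by Belinschi–Capitaine [BeC] and Bordenave–Collins [BoC]. It controls quasi-normalizers and much more [HJK].
* **Subalgebras meeting a vertex algebra.** If $A\subset M_1$ and $A\not\prec_{M_1}B$, then $\mathrm{QN}(A)\subset M_1$ [IPP]. If $M=M_1*M_2$ is Connes embeddable, $h(Q:M)=0$ and $Q\cap M_1$ is diffuse, then $Q\subset M_1$ [HJNS].

### New results

Call two subalgebras $A,C\subset qMq$ *adjacent* if $A\subset\mathrm{QN}(C)''$ and $C\subset\mathrm{QN}(A)''$. This holds if they commute, or if one is a quasi-regular subalgebra of the other. A family $(A_j)$ is *connected* if its adjacency graph is connected. Its *envelope* is the von Neumann algebra generated by all the $\mathrm{QN}(A_j)$ and by all unitaries of $qMq$ that conjugate one member onto another.

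**Theorem A.** *Let $M=M_1*_BM_2$ be any tracial amalgamated free product. Let $(A_j)$ be a connected family of von Neumann subalgebras of $qMq$, with envelope $Q$. Assume that some member is amenable relative to $M_1$ or $M_2$, or that some two members commute. Then at least one of the following holds:*

1. *$A_j\prec_MB$ for some $j$;*
2. *$Q\prec_MM_1$ or $Q\prec_MM_2$;*
3. *$Q$ is amenable relative to $B$.*

The family $\{P,P'\cap M\}$ recovers the theorem of Chifan and Houdayer. A family with one member gives Vaes' theorem with the normalizer replaced by the quasi-normalizer. For example, let $\Gamma=\Gamma_1*\Gamma_2$ with $|\Gamma_1|\ge2$ and $|\Gamma_2|\ge3$. For any trace-preserving action $\Gamma\curvearrowright B$, every amenable quasi-regular subalgebra of $B\rtimes\Gamma$ intertwines into $B$.

Longer families give a different kind of conclusion. If $u_1,\dots,u_n$ are Haar unitaries in any free product $M_1*M_2$ and $[u_k,u_{k+1}]=0$ for all $k$, then $W^*(u_1,\dots,u_n)$ is amenable or intertwines into some $M_i$.

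**Theorem B.** *Let $M_1,M_2$ be Connes embeddable tracial von Neumann algebras, and let $Q\subset M=M_1*M_2$ satisfy $h(Q:M)=0$. For every nonzero projection $e\in Q'\cap M$, either $Qe$ is amenable, or $Qe\prec_MM_i$ for some $i$.*

No amenability or exactness is assumed for the $M_i$, and $Q$ need not meet either of them.

**Corollary C (Peterson–Thom theorem for free products).** *Let $M$ be as in Theorem B. Every amenable $A\subset M$ with $A\not\prec_MM_1$ and $A\not\prec_MM_2$ lies in a unique maximal amenable subalgebra $P$. The $P$-bimodule $L^2(M)\ominus L^2(P)$ embeds in a multiple of the coarse bimodule.*

**Corollary D (Kurosh-type rigidity).** *Suppose $M_1*\dots*M_m=N_1*\dots*N_n$, where all $M_i$ and $N_j$ are nonamenable $\mathrm{II}_1$ factors. Assume one of the following.*

* *(a) Each of these factors is the envelope, inside itself, of a connected family of diffuse subalgebras with an amenable member.*
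* *(b) Each of these factors is Connes embeddable and has zero 1-bounded entropy.*

*Then $m=n$, and after a permutation $M_i$ is unitarily conjugate to $N_i$ for every $i$.*

Earlier theorems of this type are in [Oz, IPP, Pe, HU, Dr]. Class (a) contains all nonamenable factors with a diffuse amenable quasi-regular subalgebra. Class (b) contains all nonamenable Connes embeddable factors generated by two amenable subalgebras with diffuse intersection.

The paper treats only tracial algebras. I do not know whether Corollary C holds without Connes embeddability.

### Method and credits

We adjoin to $M$ a projection playing the role of a half-tree, and we study central states on the resulting algebra. Central states are used in a related way in [BC]. The key step, Theorem 4.3, shows that all such states live on a module of $M$-dimension at most $9$. It is an analogue of Adams' theorem that an amenable treed equivalence relation has at most two ends [Ad]. Its starting point, identity (2.2), is a dual form of the free Cotlar identity of Mei and Ricard [MR]. Neither weak amenability nor [PV] is used.

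The concentration step in Theorem B follows [HJNS, Ha2]. The norm estimate there represents a Gaussian matrix on Fock space and passes to the Toeplitz relations in an ultraproduct. For these techniques see [BKNPW] and [Sh]. We prove the estimate we need.

## 2. Tree representations

Write $E=E_B$, $M_i^\circ=M_i\cap\ker E$ and $i'=3-i$. A *reduced word* is a product $x_1\cdots x_n$, $n\geq1$, whose letters lie alternately in $M_1^\circ$ and $M_2^\circ$. Let $\mathcal A\subset M$ be the weakly dense $*$-algebra spanned by $B$ and the reduced words.

Let $L_i$ be the projection of $L^2(M)$ onto the closed span of the reduced words beginning in $M_i^\circ$. It commutes with the right action of $M_{i'}$. Put $L=L_1$, and let $R$ be the projection onto the closed span of the reduced words ending in $M_1^\circ$. The projections $L$ and $R$ commute and preserve $\mathcal A$.

A *tree representation* is a unital $*$-representation of $\mathcal A$ on a Hilbert space $K$, together with projections $p_1+p_2=1$ such that
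$$p_ixp_i=E(x)p_i\qquad(x\in M_i).$$
The $p_i$ then commute with $B$. Put $p=p_2$. Let $\mathcal B$ be the universal C$^*$-algebra for these relations, and let $\mathcal B_0$ be its dense $*$-subalgebra generated by $\mathcal A$ and $p$. The *regular* representation $\lambda$ on $L^2(M)$ is given by left multiplication and $\lambda(p)=L$.

Since $M_i^\circ p_iK\subset p_{i'}K$, a reduced word $z$ beginning in $M_i^\circ$ and ending in $M_j^\circ$ satisfies
$$p_izp_j=0.\tag{2.1}$$
Equivalently, $(p-\delta_{i1})z(p-\delta_{j1})=0$. Expanding, and treating $z\in B$ separately, we obtain
$$pzp=(Lz)p+p(Rz)-LRz+E(z)p\qquad(z\in\mathcal A).\tag{2.2}$$
Here $Lz$, $Rz$ and $LRz$ are regarded as elements of $\mathcal A\subset\mathcal B$.

A tree representation is *normal* if the action of $\mathcal A$ extends to a normal representation of $M$. Let $\mathcal N$ be the von Neumann algebra generated by $\mathcal B$ in the direct sum of all cyclic normal tree representations. It contains $M$ as a von Neumann subalgebra.

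**Lemma 2.1.** *A positive functional $\varphi$ on $\mathcal B$ with $\varphi|_{\mathcal A}=\tau(q\,\cdot)$ extends to a normal functional on $\mathcal N$, and*
$$|\varphi(bx)|,\ |\varphi(xb)|\le\|b\|\,\|x\|_2\qquad(b\in\mathcal N,\ x\in M).\tag{2.3}$$

*Proof.* In the GNS space, let $K_0$ be the largest closed $\mathcal A$-invariant subspace on which the action extends normally to $M$. It contains the cyclic vector. The vectors $\eta$ satisfying $\|z\eta\|\le C\|z\|_2$ on $\mathcal A$ for some $C$ are dense in $K_0$. For such $\eta$, (2.2) gives
$$|\langle zp\eta,p\eta\rangle|\le4C\|\eta\|\,\|z\|_2 .$$
So the vector functional of $p\eta$ extends normally to $M$, and $p\eta\in K_0$. Thus $K_0$ is $\mathcal B$-invariant, and it is the whole space. Inequality (2.3) is Cauchy–Schwarz. ∎

**Definition.** A von Neumann subalgebra $Q\subset qMq$ is *elementary* if there is a $Q$-central normal positive functional $\varphi$ on $\mathcal N$ with $\varphi|_M=\tau(q\,\cdot)$.

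In the standard form $L^2(\mathcal N)$, the vector $\xi=\varphi^{1/2}$ then satisfies $q\xi=\xi$ and $a\xi=\xi a$ for $a\in Q$.

## 3. Elementary subalgebras

**Proposition 3.1.** *If $Q\subset qMq$ is elementary, $Q\not\prec_MM_1$ and $Q\not\prec_MM_2$, then $Q$ is amenable relative to $B$.*

*Proof.* Let $H=L^2(\mathcal N)$ and let $\xi$ be as above.

*Step 1: removing the vertices.* Let $f_i\in\mathcal N$ be the projection onto $(M_ip_iH)^\perp$. It commutes with $M_i$, and $f_i\le p_{i'}$. The space $\mathcal A$ is spanned by $M_i$ and the sets $M_iwM_i$, where $w$ is a reduced word beginning and ending in $M_{i'}^\circ$. So (2.1) and normality give
$$f_izf_i=E_{M_i}(z)f_i\qquad(z\in M).$$

Let $H_i$ be the closed span of $Mf_iH$. It is spanned by $f_iH$ and the spaces $wf_iH$, where $w$ is a reduced word ending in $M_{i'}^\circ$. By (2.1), each of these lies in $p_1H$ or $p_2H$. Hence $H_i$ is an $\mathcal N$-$\mathcal N$ subbimodule.

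Choose $u_n\in\mathcal U(Q)$ witnessing $Q\not\prec_MM_i$. For $x,y\in M$ and $\eta,\eta'\in f_iH$,
$$|\langle u_nx\eta u_n^*,y\eta'\rangle|\le\|\eta\|\,\|E_{M_i}(y^*u_nx)^*\eta'\|\to0 .$$
Thus $\langle u_n\zeta u_n^*,\zeta\rangle\to0$ for every $\zeta\in H_i$. The component of $\xi$ in $H_i$ is fixed by these conjugations, so it vanishes. Therefore $\xi\in K:=(H_1+H_2)^\perp$. On $K$ we have
$$p_{i'}K=\overline{\operatorname{span}}\;M_i^\circ p_iK.\tag{3.1}$$

*Step 2: two isometries.* Put $\widetilde K=L^2(M)\otimes_BK$. Define $V_n:K\to\widetilde K$ by $V_0\eta=1\otimes\eta$ and
$$V_n(x_1\cdots x_n\eta)=x_1\cdots x_n\otimes\eta ,$$
for reduced words with $x_n\in M_i^\circ$ and $\eta\in p_iK$. For each $n$, these vectors span a dense subspace by (3.1). For two of them, $x\eta$ and $y\eta'$, repeated use of the defining relation gives $\langle x\eta,y\eta'\rangle=\langle E(y^*x)\eta,\eta'\rangle$. So the $V_n$ are isometries. They have orthogonal ranges and commute with the left action of $B$ and the right action of $\mathcal N$. Moreover,
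$$V_{n+1}xp_i=xV_np_i\quad(x\in M_i^\circ),\qquad (L_i\otimes1)V_0=0,\qquad(L_i\otimes1)V_n=V_np_{i'}\quad(n\ge1).$$

For $0<r<1$ put
$$W_i=\sqrt{1-r^2}\,\sum_{n\ge0}r^n\,(V_np_i+V_{n+1}p_{i'}).$$
The preceding relations show that $W_i$ is an isometry commuting with $M_i$ and with the right action, and that
$$W_1^*W_2=r,\qquad (L_i\otimes1)W_{i'}=r(L_i\otimes1)W_i .$$

Set $X_i=W_iK+\operatorname{ran}(L_i\otimes1)$. The last two identities say that $W_{i'}^*=rW_i^*$ on $X_i$. They also give $X_{i'}\subset W_iK+\ker(L_i\otimes1)$, and therefore $M_i^\circ X_{i'}\subset X_i$.

Let $x=x_1\cdots x_n$ be a reduced word with $x_k\in M_{i_k}^\circ$. By downward induction, $x_k\cdots x_nW_1K\subset X_{i_k}$. We can therefore move the letters out of $W_1^*xW_1$ one at a time from the left. Each change of index in the sequence $1,i_1,\dots,i_n,1$ contributes a factor $r$. Hence
$$W_1^*xW_1=r^{2m(x)}x,$$
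where $m(x)$ is the number of letters from $M_2^\circ$.

*Step 3: almost central vectors.* Let $P_r$ be the contraction of $L^2(M)$ that fixes $B$ and multiplies a reduced word $x$ by $r^{2m(x)}$. Let $\theta:L^2(M)\to K$ be the contraction $x\mapsto x\xi$. By Step 2 and normality, $W_1^*xW_1\xi=\theta(P_rx)$ for all $x\in M$. This tends to $x\xi$ as $r\to1$.

Put $\xi_r=W_1\xi$. Then $\|\xi_r\|=\|\xi\|$, and as $r\to1$,
$$\langle x\xi_r,\xi_r\rangle\to\tau(qx)\quad(x\in M),\qquad\langle u\xi_r,\xi_ru\rangle\to\|\xi\|^2\quad(u\in\mathcal U(Q)).$$
So $\|u\xi_r-\xi_ru\|\to0$. The algebra $\langle M,e_B\rangle$ acts on $\widetilde K$ and commutes with the right action. Any weak$^*$ cluster point of the vector functionals of $\xi_r$ shows that $Q$ is amenable relative to $B$. ∎

## 4. The finiteness theorem

The algebra $\mathcal B_0$ acts on $\mathcal A$ on the left and on the right by
$$b\triangleright z=\lambda(b)z,\qquad z\triangleleft b=(\lambda(b^*)z^*)^* .$$
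Elements of $\mathcal A$ act by multiplication, while $p\triangleright z=Lz$ and $z\triangleleft p=Rz$.

A sequence $(\beta_n)$ in $B$ is *small* if it is norm bounded and $\|\beta_n\|_2\to0$. A sequence $(z_n)$ in $\mathcal A$ is

* *far* if $(E(xz_ny))_n$ is small for all $x,y\in\mathcal A$;
* *null* if it is a finite sum of sequences $(x\beta_ny)_n$ with $x,y\in\mathcal A$ and $(\beta_n)$ small.

Null sequences are far. Far sequences need not be norm bounded.

**Lemma 4.1.** *Let $b,c\in\mathcal B_0$ and let $(z_n)$ be far.*

*(a) The sequence $b\triangleright(z_n\triangleleft c)-(b\triangleright z_n)\triangleleft c$ is null.*

*(b) Modulo a finite sum of sequences $c_1\beta_nc_2$, with $c_1,c_2\in\mathcal B_0$ and $(\beta_n)$ small,*
$$bz_nc\equiv(b\triangleright z_n)c+b(z_n\triangleleft c)-b\triangleright(z_n\triangleleft c).\tag{4.1}$$

*Proof.* (a) For $z\in\mathcal A$, the difference $L(zy)-(Lz)y$ equals $0$ if $y\in M_2$. It equals $E(z)y-E(zy)$ if $y\in M_1$, as one checks separately for $z\in M_1$ and $z\perp M_1$. By induction, every $y\in\mathcal A$ has finitely many $y_k,y_k'\in\mathcal A$ with
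$$L(zy)-(Lz)y=\sum_kE(zy_k)y_k'\qquad(z\in\mathcal A).\tag{4.2}$$
In particular $L(x\beta_ny)=(Lx)\beta_ny+\sum_kE(x\beta_ny_k)y_k'$, so $L$ preserves null sequences. Also $E(x\,Lz)=E((Rx)z)$. Together with (4.2), this shows that $L$ preserves far sequences. Taking adjoints gives the same facts for $R$.

Both actions thus descend to the vector space $\mathcal X=\{\text{far}\}/\{\text{null}\}$. Their generators commute on $\mathcal X$, by (4.2), its adjoint, and $LR=RL$. So the two actions commute on $\mathcal X$.

(b) Let $\mathcal Y$ be the $\mathcal B_0$-bimodule of all sequences in $\mathcal B_0$, modulo the sums in the statement. Let $\iota:\mathcal X\to\mathcal Y$ be the map induced by $\mathcal A\subset\mathcal B_0$. For a linear map $F:\mathcal X\to\mathcal Y$ put
$$(\partial_bF)(z)=bF(z)-F(b\triangleright z),\qquad(\partial'_cF)(z)=F(z)c-F(z\triangleleft c).$$
By (a), $\partial_b$ and $\partial_c'$ commute. For fixed $F$, the sets $\{b:\partial_bF=0\}$ and $\{c:\partial'_cF=0\}$ are subalgebras.

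We have $\partial_x\iota=\partial_x'\iota=0$ for $x\in\mathcal A$, and (2.2) says that $\partial_p\partial_p'\iota=0$. Taking $F=\partial_p'\iota$ gives $\partial_b\partial_p'\iota=0$ for all $b$. Taking $F=\partial_b\iota$ then gives $\partial_c'\partial_b\iota=0$ for all $c$. This is (4.1). ∎

Let $K$ be a normal tree representation, with commutant $\mathcal R=\mathcal B'\subset M'$. Write $K=\bigoplus_jL^2(M)e_j$ as a left $M$-module, with projections $e_j\in M$. Let $\zeta_j$ be the vector $e_j$ in the $j$th summand. The canonical semifinite trace on $M'$ is $\operatorname{Tr}(T)=\sum_j\langle T\zeta_j,\zeta_j\rangle$. For $\kappa>0$ define a convex set of normal states on $\mathcal R$:
$$\mathcal S_\kappa=\{\operatorname{Tr}(D\,\cdot)|_{\mathcal R}:\ D\in M',\ 0\le D\le\kappa^2,\ \operatorname{Tr}D=1\}.$$

**Proposition 4.2.** *Let $\xi\in K$ be a unit vector whose state $\omega_\xi$ on $\mathcal R$ lies in the norm closure of $\mathcal S_\kappa$. Let $T_n\in\mathcal R$ and $z_n\in M$ be contractions, with $\|E(xz_ny)\|_2\to0$ for all $x,y\in M$. Then*
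$$\limsup_n|\langle z_nT_n\xi,\xi\rangle|\le3\kappa .$$

*Proof.* Since $\langle z_nT_n\xi,\xi\rangle=\langle T_n\xi,z_n^*\xi\rangle$, Kaplansky's theorem lets us assume $z_n\in\mathcal A$. Then $(z_n)$ is far.

Fix $\varepsilon>0$. Choose $D$ as above with $\|\omega_\xi-\operatorname{Tr}(D\,\cdot)|_{\mathcal R}\|<\varepsilon^2$, and put $\eta_j=D^{1/2}\zeta_j$. Then $\sum_j\|\eta_j\|^2=1$, the vector $\eta=(\eta_j)\in\bigoplus_jK$ induces the state $\operatorname{Tr}(D\,\cdot)$ on $\mathcal R$, and
$$\Big\|\sum_jx_j\eta_j\Big\|\le\kappa\Big(\sum_j\|x_j\|_2^2\Big)^{1/2}\qquad(x_j\in M).\tag{4.3}$$

Embed the cyclic $\mathcal R$-modules generated by $\eta$ and $\xi$ into $L^2(\mathcal R)$, sending these vectors to the square roots of their states. By the Powers–Størmer inequality, we obtain an $\mathcal R$-modular contraction $b:\bigoplus_jK\to K$ with $\|b\eta-\xi\|<\varepsilon$. Its entries lie in $\mathcal R'=\mathcal B''$. Truncate this row, apply Kaplansky's theorem, and lift to $\mathcal B$. This gives finitely many $b_j\in\mathcal B_0$ with
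$$\Big\|\sum_jb_jb_j^*\Big\|_{\mathcal B}\le1,\qquad\xi':=\sum_jb_j\eta_j,\qquad\|\xi'-\xi\|<\varepsilon .$$
Note that $\|\xi'\|\leq1$. Applying the row bound in the regular representation gives
$$\sum_j\|b_j^*\triangleright z\|_2^2\le\|z\|_2^2,\qquad\sum_k\|z\triangleleft b_k\|_2^2\le\|z\|_2^2 .\tag{4.4}$$

Now apply (4.1) to each term of
$$\langle z_nT_n\xi',\xi'\rangle=\sum_{j,k}\langle b_j^*z_nb_kT_n\eta_k,\eta_j\rangle .$$
The error terms tend to zero, because $\beta_n^*\to0$ strongly on $K$. So, up to $o(1)$, this sum equals
$$\Big\langle T_n\xi',\sum_j(b_j^*\triangleright z_n)^*\eta_j\Big\rangle+\Big\langle T_n\sum_k(z_n\triangleleft b_k)\eta_k,\xi'\Big\rangle-\sum_j\Big\langle T_n\sum_k\big(b_j^*\triangleright(z_n\triangleleft b_k)\big)\eta_k,\eta_j\Big\rangle .$$
By (4.3) and (4.4), each of the three terms has modulus at most $\kappa$. For the third term we also use Cauchy–Schwarz in $j$. The limsup in the statement is therefore at most $3\kappa+2\varepsilon$. ∎

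Let $\rho$ be the right action of $\mathcal N$ on $L^2(\mathcal N)$. Then $d=\operatorname{Tr}\circ\rho$ is a faithful normal tracial weight on $\mathcal N$, not necessarily semifinite. On projections, $d(e)=\dim_M(L^2(\mathcal N)e)$.

**Theorem 4.3.** *Let $A\subset qMq$ with $A\not\prec_MB$. Among the projections $e\in A'\cap q\mathcal Nq$ with $d(e)<\infty$ there is a largest one, $s(A)$. It has the following properties.*

1. *$d(s(A))\le9$.*
2. *Every $A$-central normal positive functional on $\mathcal N$ supported under $q$ is supported under $s(A)$.*
3. *$s(A)$ commutes with $\mathrm{QN}(A)$.*

*Proof.* Choose $u_n\in\mathcal U(A)$ witnessing $A\not\prec_MB$. Let $\varphi$ be an $A$-central normal state supported under $q$, and put $\xi=\varphi^{1/2}$. Then $\langle u_n\rho(u_n^*)\xi,\xi\rangle=1$. So whenever Proposition 4.2 applies to $\xi$ with constant $\kappa$, we must have $\kappa\ge1/3$.

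(1) Let $e\in A'\cap q\mathcal Nq$ be a projection with $0<d(e)<\infty$. Take $\varphi=d(e\,\cdot)/d(e)$ and $K=L^2(\mathcal N)$. The state of $\xi$ on $\mathcal R=\rho(\mathcal N)$ is given by $D=\rho(e)/d(e)$. Hence $d(e)^{-1/2}\ge1/3$, that is, $d(e)\le9$. Since $d(e\vee f)\le d(e)+d(f)$, these projections form an upward directed set. Their supremum $s(A)$ has $d(s(A))\le9$ by normality.

(2) Let $z$ be the supremum of all $d$-finite projections of $\mathcal N$. It is central, and $d$ is semifinite on $\mathcal Nz$. Take $K=L^2(\mathcal N)(1-z)$. Every nonzero projection of $\mathcal R=\rho(\mathcal N(1-z))$ has infinite trace $\operatorname{Tr}$.

We claim that for every $\kappa>0$, the set $\mathcal S_\kappa$ is norm dense in the normal states of this $\mathcal R$. Let $T=T^*\in\mathcal R$, let $t$ be the maximum of its spectrum, and let $\varepsilon>0$. The projection $1_{[t-\varepsilon,t]}(T)$ has infinite trace. It therefore dominates a projection $f\in M'$ with $\kappa^{-2}\le\operatorname{Tr}f<\infty$. The density $D=f/\operatorname{Tr}f$ gives a state in $\mathcal S_\kappa$ whose value at $T$ is at least $t-\varepsilon$. The Hahn–Banach theorem proves the claim.

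Taking $\kappa<1/3$, we see that no $A$-central normal state is supported under $q(1-z)$. So a functional as in (2) is supported under $z$, and it equals $d(h\,\cdot)$ for some positive $h\in L^1(\mathcal Nz,d)$. This $h$ commutes with $A$. Its spectral projections $1_{[\varepsilon,\infty)}(h)$ are $d$-finite and lie under $q$, so they lie under $s(A)$.

(3) Write $s=s(A)$ and suppose $Ax\subset\sum_{k=1}^mx_kA$. Let $e\in\mathcal N$ be the projection onto the closed span of $AxsL^2(\mathcal N)$. It commutes with $A$ and lies under $q$. Since $A$ commutes with $s$, the projection $e$ lies under the join of the left supports of the $x_ks$. Thus $d(e)\le m\,d(s)<\infty$. By maximality $e\le s$, so $xs=sxs$. For $x\in\mathrm{QN}(A)$ the same applies to $x^*$, and hence $xs=sx$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *A subalgebra $A\subset qMq$ is elementary in each of the following cases.*

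*(a) $A$ is amenable relative to some $M_i$.*

*(b) $A$ commutes with a subalgebra $C\subset qMq$ such that $C\not\prec_MB$.*

*Proof.* (a) Setting $\pi(p_i)=L_{i'}$ defines a tree representation $\pi$ on $L^2(M)$ with values in $\langle M,e_{M_i}\rangle$. Let $\Omega$ be an $A$-central positive functional on this algebra with $\Omega|_M=\tau(q\,\cdot)$. Extend $\varphi=\Omega\circ\pi$ to $\mathcal N$ by Lemma 2.1. For $b\in\mathcal B$ and $a\in M$, approximating $a$ in $\|\cdot\|_2$ by elements of $\mathcal A$ gives $\varphi(ba)=\Omega(\pi(b)a)$ and $\varphi(ab)=\Omega(a\pi(b))$. So $\varphi$ is $A$-central.

(b) Choose $v_n\in\mathcal U(C)$ witnessing $C\not\prec_MB$, and a free ultrafilter $\omega$. Extend $\varphi(b)=\lim_\omega\langle\lambda(b)v_n,v_n\rangle$ to $\mathcal N$ by Lemma 2.1. Approximate the $v_n$ by contractions in $\mathcal A$. Lemma 4.1(a) then gives
$$\lim_\omega\langle\lambda(b)(v_ny),v_n\rangle=\lim_\omega\langle\lambda(b)v_n,v_ny^*\rangle\qquad(b\in\mathcal B_0,\ y\in\mathcal A).$$
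Both sides are $\|\cdot\|_2$-continuous in $y$, so the identity holds for $y=a\in A$. Since $v_n$ commutes with $a$ and $a^*$, it reads $\varphi(ba)=\varphi(ab)$, by (2.3). By normality this holds for all $b\in\mathcal N$. ∎

*Proof of Theorem A.* Assume that $A_j\not\prec_MB$ for all $j$. If $A_j$ and $A_k$ are adjacent, Theorem 4.3(3) shows that $A_j$ commutes with $s(A_k)$. Hence $s(A_k)\le s(A_j)$, and by symmetry they are equal. By connectedness, all the $s(A_j)$ equal one projection $s$.

If $uA_ju^*=A_k$, then $us(A_j)u^*=s(A_k)$, so $u$ commutes with $s$. Together with Theorem 4.3(3), this shows that $Q$ commutes with $s$. Thus $\psi=d(s\,\cdot)$ is a bounded $Q$-central normal functional on $\mathcal N$.

By Lemma 5.1, some $A_j$ is elementary, say with functional $\varphi$. By Theorem 4.3(2), $\varphi$ is supported under $s$. If $x\in(qMq)_+$ and $\psi(x)=0$, then $sxs=0$, so $\tau(x)=\varphi(x)=0$. Therefore $\psi|_M=\tau(g\,\cdot)$, where $g\in L^1(Q'\cap qMq)_+$ has support $q$.

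Put $k_n=g^{-1/2}1_{[1/n,\infty)}(g)$. The vectors $k_n\psi^{1/2}$ are $Q$-central. They form a Cauchy sequence, since for $m>n$
$$\|(k_m-k_n)\psi^{1/2}\|^2=\tau(1_{[1/m,1/n)}(g)).$$
Their limit is a $Q$-central vector inducing $\tau(q\,\cdot)$ on $M$. So $Q$ is elementary, and Proposition 3.1 finishes the proof. ∎

## 6. Proof of Theorem B

In this section $B=\mathbb C$. Matrices carry the normalized trace $\operatorname{tr}$ and its norm $\|\cdot\|_2$.

Choose generating sequences $x=(x_k)$ of $M$ and $y=(y_k)$ of $Q$, consisting of self-adjoint elements of norm less than $1$. We take $x$ to be the union of generating sequences of $M_1$ and $M_2$. Given a neighbourhood $\mathcal O$ of the law of $(x,y)$, a *microstate* is a pair $(x',y')$ of sequences of self-adjoint contractions in $\mathbb M_N$ whose law lies in $\mathcal O$.

By the definition of 1-bounded entropy ([Ha1]; see also the appendix of [HJK]), $h(Q:M)\le0$ means:

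> **(H)** For all $m\in\mathbb N$ and $\varepsilon,\delta>0$ there is $\mathcal O$ with the following property. For all large $N$ there is a set of at most $e^{\delta N^2}$ $m$-tuples of self-adjoint contractions such that, for every microstate $(x',y')$, the tuple $(y'_k)_{k\le m}$ is coordinatewise within $\varepsilon$ in $\|\cdot\|_2$ of a unitary conjugate of one of them.

We will prove the following.

**Claim.** *For all $m$ and $\varepsilon>0$ there is a state $\varphi$ on $\mathcal B$ with $\varphi|_{\mathcal A}=\tau$ whose normal extension satisfies*
$$|\varphi(by_k)-\varphi(y_kb)|\le8\varepsilon\|b\|\qquad(b\in\mathcal B,\ k\le m).$$

The claim implies the theorem. Take a weak$^*$ cluster point $\varphi$ on $\mathcal B$ of these states as $m\to\infty$ and $\varepsilon\to0$. By Lemma 2.1 and the uniform estimate (2.3), its normal extension has every $y_k$ in its centralizer. So $Q$ is elementary. The functional $\varphi(e\cdot e)$ shows that $Qe$ is elementary, and Proposition 3.1 applies.

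Fix $m$ and $\varepsilon$. Choose self-adjoint polynomials $P_k$ with $\|P_k(x)-y_k\|_2<\varepsilon$ for $k\le m$.

### Step 1: concentration

The algebra $\mathcal D=M_1\,\bar\otimes\,M_2$ is Connes embeddable. Choose self-adjoint contractions $D_{N,k}\in\mathbb M_N$ converging in law to the generators $x_k$, viewed in $\mathcal D$.

Let $X$ be a normalized $N\times N$ GUE matrix. By Voiculescu's asymptotic freeness theorem (see [AGZ, §5.4]), $(D_N,X)$ converges in law, in probability, to the generators of $\mathcal D*W^*(S)$, where $S$ is a standard semicircular element. Also $\mathbb P(\|X\|\le3)\to1$.

Choose $\alpha>0$ with $\tau(e^{i\alpha S})=J_1(2\alpha)/\alpha=0$, where $J_1$ is the Bessel function. Then $M_1$ and $e^{i\alpha S}M_2e^{-i\alpha S}$ are free. Define
$$x_k(X)=\begin{cases}D_{N,k}&\text{for the generators of }M_1,\\ e^{i\alpha X}D_{N,k}e^{-i\alpha X}&\text{for the generators of }M_2.\end{cases}$$
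Thus $x(X)$ converges in law, in probability, to $x$ viewed in $M$. The maps $X\mapsto P_k(x(X))$, $k\le m$, are $C$-Lipschitz for $\|\cdot\|_2$, with $C$ independent of $N$.

Choose $\delta>0$ with $4C\sqrt\delta\le\varepsilon$, and take $\mathcal O$ from (H). Shrink $\mathcal O$ so that all microstates satisfy $\|P_k(x')-y'_k\|_2<\varepsilon$ for $k\le m$.

With probability tending to $1$, the tuple $x(X)$ extends to a microstate. To see this, approximate the finitely many relevant $y_k$ closely enough by self-adjoint polynomials in $x$, evaluate these at $x(X)$, and truncate their spectra to $[-1,1]$.

By the pigeonhole principle, there are self-adjoint contractions $(Y_{N,k})_{k\le m}$ such that the set
$$\Omega_N=\{X:\ \exists w\in\mathcal U(N)\ \ \forall k\le m,\ \ \|P_k(x(X))w-wY_{N,k}\|_2\le2\varepsilon\}$$
has probability at least $\frac12e^{-\delta N^2}$ for large $N$.

Let $f=\operatorname{dist}(\cdot,\Omega_N)$. Gaussian concentration gives $\mathbb P(|f-\mathbb Ef|\ge t)\le2e^{-N^2t^2/2}$. With $t=2\sqrt\delta$, this first forces $\mathbb Ef<2\sqrt\delta$ for large $N$, and then gives $\mathbb P(f<4\sqrt\delta)\to1$. So, with probability tending to $1$, there is a unitary $w$ such that
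$$\|P_k(x(X))w-wY_{N,k}\|_2\le3\varepsilon\qquad(k\le m).\tag{6.1}$$

### Step 2: Toeplitz relations

Write $X=\sum_\mu g_\mu A_\mu$, where the $g_\mu$ are independent standard Gaussians and $(\sqrt NA_\mu)$ is a Hermitian orthonormal basis of $\mathbb M_N$ for the unnormalized trace. On polynomials in Gaussian $L^2$ space,
$$g_\mu=a_\mu+a_\mu^*,\qquad a_\mu=\partial/\partial g_\mu,\qquad[a_\mu,a_\nu^*]=\delta_{\mu\nu}.$$
Let $\mathcal H_N$ be the Hilbert space of square-integrable functions of $X$ with values in $L^2(\mathbb M_N)$. On polynomial functions put $\ell_N=\sum_\mu A_\mu\otimes a_\mu^*$, with matrices acting by left multiplication. Then left multiplication by $X$ is $\ell_N+\ell_N^*$. For $c\in\mathbb M_N$,
$$\ell_N^*c\,\ell_N=\operatorname{tr}(c)+\sum_{\mu,\nu}A_\mu cA_\nu\otimes a_\nu^*a_\mu .$$

The $j$th Wiener chaos is the $j$th symmetric tensor power of $\mathbb C^{N^2}$. On it, the last term is the restriction of a sum of $j$ amplified copies of
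$$G_c=\sum_{\mu,\nu}A_\mu cA_\nu\otimes e_{\nu\mu}\ \in\ \mathbb B(\mathbb C^N\otimes\mathbb C^{N^2}).$$
Identify $\mathbb C^{N^2}$ with $\mathbb M_N$ by $e_\mu\mapsto\sqrt NA_\mu$. In matrix units,
$$G_c(e_k\otimes E_{ij})=N^{-1}e_i\otimes E_{kj}c,$$
so $\|G_c\|=\|c\|/N$. Hence, on polynomial functions of degree at most $j$,
$$\|\ell_N^*c\,\ell_N-\operatorname{tr}(c)\|\le j\|c\|/N.\tag{6.2}$$

Fix a free ultrafilter $\omega$. In the Hilbert space ultraproduct of the $\mathcal H_N$, let $\mathcal H$ be the closure of the space of bounded sequences of polynomial functions of degree $o(N)$. The following operators act on $\mathcal H$:

* $d_k$, induced by left multiplication by $D_{N,k}$;
* $t_k$, induced by right multiplication by $Y_{N,k}$;
* $\ell$ and its adjoint $\ell^*$, induced by $\ell_N$ and $\ell_N^*$. These are bounded by (6.2).

The $t_k$ are self-adjoint and commute with $\ell$ and with every $d_j$. Put $S=\ell+\ell^*$. By (6.2), every polynomial $c$ in the $d_k$ satisfies
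$$\ell^*c\,\ell=\tau_{\mathcal D}(c).\tag{6.3}$$

Let $Z$ be a polynomial in the $d_k$, the $t_k$ and $S$. Let $Z_N(X)$ be the corresponding random operator on the $N^2$-dimensional space $L^2(\mathbb M_N)$, with $S$ replaced by left multiplication by $X$. Fix $\gamma>\|Z\|_{\mathcal H}$ and put $j=\lceil\sqrt N\rceil$.

By the definition of $\mathcal H$, for $\omega$-almost all $N$ the operator $Z_N^*Z_N$ has norm at most $\gamma^2$ on polynomial functions of degree at most $2j\deg Z$. Summing over an orthonormal basis $(v)$ of constant functions gives
$$\mathbb E\|Z_N(X)\|^{4j}\le\sum_v\|(Z_N^*Z_N)^jv\|_{\mathcal H_N}^2\le N^2\gamma^{4j}.$$
By Markov's inequality,
$$\lim_\omega\mathbb P\big(\|Z_N(X)\|>\gamma'\big)=0\qquad\text{for every }\gamma'>\|Z\|_{\mathcal H}.\tag{6.4}$$

### Step 3: a tree representation

Apply a diagonal argument to the countably many polynomials with coefficients in $\mathbb Q[i]$. It gives deterministic matrices $X_N$ and unitaries $w_N$ such that, along $\omega$:

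* $\|X_N\|\le3$ and (6.1) holds;
* $(D_N,X_N)$ converges to the free law of Step 1;
* $\lim_\omega\|Z_N(X_N)\|\le\|Z\|_{\mathcal H}$ for all $Z$, by (6.4).

Therefore $Z\mapsto\lim_\omega\langle Z_N(X_N)w_N,w_N\rangle$ defines a state on $C^*(d,t,S)\subset\mathbb B(\mathcal H)$. Extend it to a state on $C^*(d,t,\ell)$ and pass to the GNS representation, with cyclic vector $\xi$. The tuple $(d,S)$ has the free law in the state $\xi$.

Let $K$ be the closure of $C^*(1,d,\ell)\xi$. It is spanned by the vectors
$$c_1\ell c_2\ell\cdots c_j\ell\,c\,\xi\qquad(j\ge0),$$
where the $c_i$ are polynomials in $d$ and $c$ is a polynomial in $(d,S)$. Indeed, their span is invariant under $d$ and $\ell$. It is invariant under $\ell^*$ by (6.3) when $j\ge1$, and by $\ell^*=S-\ell$ when $j=0$.

Each of these vectors induces a normal functional on $\mathcal D$. For $j\ge1$ this follows from (6.3), and for $j=0$ it follows from the free law. So the $d_k$ define a normal representation $\sigma$ of $\mathcal D$ on $K$, and (6.3) holds for all $c\in\sigma(\mathcal D)$.

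On $K$ put $U=e^{i\alpha S}$, $p_1=\ell\ell^*$ and $p_2=1-p_1$. Since $B=\mathbb C$, the algebra $\mathcal A$ is the algebraic free product of $M_1$ and $M_2$. Let it act on $K$ by $\sigma$ on $M_1$ and by $U\sigma(\cdot)U^*$ on $M_2$.

We check that this is a tree representation. Relation (6.3) gives $p_1\sigma(a)p_1=\tau(a)p_1$ for $a\in\mathcal D$. Since $\ell$ is an isometry, $p_2S^np_2$ is the $n$th semicircular moment times $p_2$. So $p_2U^*p_2=0$, that is, $U^*p_2=p_1U^*p_2$. It follows that $p_2U\sigma(a)U^*p_2=\tau(a)p_2$, as required.

Let $\varphi$ be the vector state of $\xi$ on $\mathcal B$. By the free law and the choice of $\alpha$, we have $\varphi|_{\mathcal A}=\tau$. The compression $t_k'$ of $t_k$ to $K$ is self-adjoint and commutes with $\mathcal B$. By (6.1),
$$\|P_k(x)\xi-t_k'\xi\|\le3\varepsilon .$$
Since $\langle bt_k'\xi,\xi\rangle=\langle b\xi,t_k'\xi\rangle$, we get $|\varphi(bP_k(x))-\varphi(P_k(x)b)|\le6\varepsilon\|b\|$. By (2.3), replacing $P_k(x)$ by $y_k$ costs at most $2\varepsilon\|b\|$. This proves the claim and Theorem B. ∎

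## 7. Proofs of the corollaries

We use the following properties of 1-bounded entropy, from [Ha1] and listed in [HJK, §2]. Here $M$ is Connes embeddable; free products of Connes embeddable algebras are again so.

* $0\le h(Q:M)\le h(Q)$, and $h(Q:M)=0$ if $Q$ is amenable.
* The condition $h(\,\cdot:M)=0$ is preserved by joins of two algebras with diffuse intersection, and by increasing unions of diffuse algebras.
* For diffuse $P$, let $H_P\subset L^2(M)$ be the common kernel of all bounded $P$-bimodular maps into $L^2(P)\otimes L^2(P)$. Then $h(W^*(H_P):M)=h(P:M)$, and $H_P^\perp$ embeds in a multiple of the coarse bimodule.

*Proof of Corollary C.* The algebra $A$ is diffuse, since $A\not\prec_M\mathbb C$. Let $P$ be generated by all amenable subalgebras containing $A$. The first two properties give $h(P:M)=0$. No algebra containing $A$ intertwines into $M_1$ or $M_2$, so $P$ is amenable by Theorem B. It is therefore the unique maximal amenable algebra containing $A$.

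By the third property and Theorem B, the algebra $W^*(H_P)\supset P$ is also amenable, so it equals $P$. Thus $H_P=L^2(P)$, which gives the last assertion. ∎

For Corollary D we use two facts about a free product $M=P_1*P_2$ of $\mathrm{II}_1$ factors, from [IPP, Theorem 1.1 and the proof of Theorem 5.1].

* (i) If $Q\subset P_1$ is diffuse, then $Q\not\prec_MP_2$, and every $v\in M$ with $Qv\subset vP_1$ lies in $P_1$.
* (ii) If $Q\subset M$ is diffuse, $Q'\cap M=\mathbb C$ and $Q\prec_MP_1$, then $Q$ is unitarily conjugate into $P_1$.

*Proof of Corollary D.* Call the common free product $M$. By (i), $M_i'\cap M=\mathbb C$. If $n\geq2$, write $M=N_1*(N_2*\dots*N_n)$. Apply Theorem A in case (a), where diffuseness excludes its first alternative, and Theorem B in case (b). Since $M_i$ is nonamenable, it intertwines into one of the two free factors. By (ii) it is unitarily conjugate into that factor.

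By induction on $n$, there are a map $\sigma$ and unitaries $u_i$ with $u_iM_iu_i^*\subset N_{\sigma(i)}$. By symmetry there are a map $\pi$ and unitaries $v_j$ with $v_jN_jv_j^*\subset M_{\pi(j)}$. With $w=v_{\sigma(i)}u_i$ we obtain
$$wM_iw^*\subset v_{\sigma(i)}N_{\sigma(i)}v_{\sigma(i)}^*\subset M_{\pi\sigma(i)} .$$
By (i), $\pi\sigma(i)=i$ and $w\in M_i$. Both inclusions are therefore equalities, so $u_iM_iu_i^*=N_{\sigma(i)}$. Symmetrically $\sigma\pi=\mathrm{id}$, and hence $m=n$. ∎
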